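# Implosion for the compressible Navier–Stokes equations for every adiabatic exponent $1<\gamma<1+2/\sqrt3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth non-radial imploding solutions of the three-dimensional barotropic Navier–Stokes equations, on $\mathbb R^3$ and on tori, for every $\gamma\in(1,1+2/\sqrt3)$. Earlier results left out a non-explicit, at most countable set of exponents and relied on computer verification. We show that for every $\gamma>1$ the Euler equations have analytic self-similar profiles whose speeds accumulate at the critical speed. No non-degeneracy condition and no computer assistance are needed. We also prove non-radial finite-codimension stability for Navier–Stokes without repulsivity outside the sonic sphere, with implosion at any prescribed finite set.

## 1. Introduction

Let $\Omega$ be $\mathbb R^3$ or a flat three-dimensional torus, and consider
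$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \rho(\partial_tu+u\cdot\nabla u)+\tfrac1\gamma\nabla\rho^\gamma=\mathcal Au:=\nu\Delta u+\nu'\nabla\operatorname{div}u. \tag{1.1}$$
Either $\nu>0$ and $\nu'\ge0$ (Navier–Stokes), or $\nu=\nu'=0$ (Euler). For $r>1$ put
$$\ell=\frac2{\gamma-1},\qquad c=\rho^{1/\ell},\qquad a=r-1,\qquad \lambda(t)=\big(r(T-t)\big)^{1/r}.$$

A *profile with speed $r$* is a smooth map $Z(y)=(\bar u(R)\,y/R,\ \ell\bar c(R))$ on $\mathbb R^3$, where $R=|y|$, such that $\bar c>0$ and
$$a\bar u+(R+\bar u)\bar u'+\ell\bar c\bar c'=0,\qquad a\bar c+(R+\bar u)\bar c'+\frac{\bar c}{\ell}\Big(\bar u'+\frac{2\bar u}R\Big)=0. \tag{1.2}$$
Then $(u,\ell c)=\lambda^{-a}Z(x/\lambda)$ solves the Euler equations. On this solution the viscous term has relative size $\lambda^\delta$, where
$$\delta=(\ell+1)a-1.$$
The known profiles have $r<r_*$, where
$$r_*=1+\frac2{(1+\sqrt\ell)^2}\quad(\ell\ge3),\qquad r_*=\frac{\ell+3}{\ell+\sqrt3}\quad(\ell\le3).$$
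The conditions $r<r_*$ and $\delta>0$ are compatible exactly when $\gamma<1+2/\sqrt3$ (see Section 5).

### Previous results

* Merle, Raphaël, Rodnianski and Szeftel [1, 2] constructed profiles with $r_n\to r_*$, and radial Navier–Stokes implosions. They require $\gamma\ne5/3$ and the non-vanishing of a series $S_\infty(3,\ell)$, which was checked numerically not to vanish identically. This excludes a non-explicit, at most countable set of exponents.
* Buckmaster, Cao-Labora and Gómez-Serrano [3] found a profile for each $\gamma>1$. For $\gamma=7/5$ they obtained a sequence $r_n\to r_*$ and viscous implosion. Shao, Wang, Wei and Zhang [5] obtained both for $\gamma=5/3$. These two papers use computer assistance.
* Cao-Labora, Gómez-Serrano, Shi and Staffilani [4, Theorems 1.2 and 1.3] proved non-radial finite-codimension stability on $\mathbb T^3$ and $\mathbb R^3$ for $\nu'=0$. They assume that a profile with $\delta>0$ is given, that it satisfies (A1) below, and that
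$$\Lambda(R):=\min\{1+\bar u',\,1+\bar u/R\}-|\bar c'|$$
has a positive lower bound on all of $[0,\infty)$.

Viscous implosion was thus known for $\gamma=7/5$, for $\gamma=5/3$, and for $\gamma<1+2/\sqrt3$ outside the exceptional set. That set is still present in the recent work of Gu and Huang [6] on the heat-conducting system.

### New results

Write $A\lesssim B$ for $A\le CB$, and $A\approx B$ if also $B\lesssim A$.

**Theorem 1.** *Let $1<\gamma<1+2/\sqrt3$, $\nu>0$, $\nu'\ge0$, and let $X=\{x_1,\dots,x_J\}\subset\Omega$ be finite and nonempty. There are analytic profiles with speeds $r_n\uparrow r_*$ such that, for each of them and all small $T>0$, system (1.1) has a smooth solution on $[0,T)$ with*
$$\rho(x,t)\approx\min\{1,\lambda+\operatorname{dist}(x,X)\}^{-\ell a},\qquad \lim_{t\uparrow T}\lambda^a(u,\ell c)(x_i+\lambda y,t)=Z(y),$$
*locally uniformly in $y$, for each $i$. On $\mathbb R^3$ the data are constant outside a compact set. The blow-up is stable with finite codimension under non-radial perturbations, in the sense of Theorem 3.*

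Call a profile *admissible* if

* **(A1)** $|\nabla^nZ|\lesssim_n\langle R\rangle^{-a-n}$ for all $n\ge0$, and $\bar c\gtrsim\langle R\rangle^{-a}$;
* **(A2)** $R+\bar u-\bar c>0$ for $R>1$;
* **(A3)** $\Lambda>0$ on $[0,1]$.

The radius $1$ is a normalization, since $Z\mapsto k^{-1}Z(k\,\cdot)$ preserves (1.2). Under the hypotheses of [4], $R+\bar u-\bar c$ is increasing and has one zero. So those hypotheses imply admissibility after a dilation.

**Theorem 2.** *For every $\gamma>1$ there are real-analytic admissible profiles with speeds $r_n\uparrow r_*$.*

For the stability theorem, fix disjoint embedded balls $B(x_i,2\varrho)$. Fix cutoffs $0\le\chi_i\le1$ supported in them and equal to $1$ on $B(x_i,\varrho)$. Fix any smooth background $z_b=(u_b,\ell c_b)$ with $c_b>0$, constant outside a compact set if $\Omega=\mathbb R^3$. Put $\varepsilon=\frac12\min\{\delta,1\}$ for Navier–Stokes and $\varepsilon=\frac12$ for Euler. Define
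$$z_*=(u_*,\ell c_*)=\sum_i\chi_i\,\lambda^{-a}Z\Big(\frac{x-x_i}\lambda\Big)+\Big(1-\sum_i\chi_i\Big)z_b,$$
$$d=\min\{1,\lambda+\operatorname{dist}(x,X)\},\qquad \|f\|_t^2=\sum_{n\le N}\int_\Omega d^{\,2a-2\varepsilon-3+2n}|\nabla^nf|^2\,dx.$$

**Theorem 3.** *Let $Z$ be admissible, with $\delta>0$ if $\nu>0$. For every large $N$ there are $\theta,T_0,C>0$ with the following property. For $T\le T_0$ there is a space $V_T\subset C_c^\infty(\bigcup_iB(x_i,3\lambda(0));\mathbb R^4)$, of finite dimension independent of $T$. For every $g\in H^\infty(\Omega;\mathbb R^4)$ with $\|g\|_{t=0}\le\theta$ there is $h\in V_T$ such that the solution $z=(u,\ell c)$ of (1.1) with*
$$z(0)=z_*(0)+g+h$$
*is smooth on $[0,T)$ and satisfies*
$$\|z-z_*\|_t\le C\theta,\qquad |z-z_*|\le Cd^{\,\varepsilon-a},\qquad c_*/2\le c\le2c_*.$$

Compared with [4], the existence of a profile is no longer a hypothesis, and repulsivity is required only inside the sonic sphere. We also allow general viscosity, an arbitrary background, and several singular points. The last extension was suggested in a remark in [4].

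We make no claim about Navier–Stokes for $\gamma\ge1+2/\sqrt3$. We do not prove that $S_\infty\neq0$; we show that this condition is unnecessary. We also do not prove $\Lambda>0$ for all $R>1$ for our profiles, which is why Theorem 3 is needed.

### Method

The phase portrait and the idea of letting $r\to r_*$ come from [1]. Kristiansen and Szmolyan [7] explain the resulting oscillations through the unfolding of a saddle-node. Complex time is a standard tool for such unfoldings [8].

Our new step is to show that the mismatch between two distinguished orbits is a bounded holomorphic function of a large parameter in a half-plane. It is not identically zero, as we see by analytic continuation to the explicitly solvable limit $r\to1$. The Blaschke condition then replaces the non-degeneracy condition.

The proof of Theorem 3 follows the scheme of [2, 3, 4]: a local semigroup estimate, a global high-order energy estimate, and Brouwer's theorem. The use of a weight and (A2) in place of exterior repulsivity is due, for Euler, to Chen, Cialdea, Shkoller and Vicol [9].

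Section 4 is independent of Sections 2 and 3, and reuses some letters.

## 2. The phase portrait

A dot denotes $R\,d/dR$. Set $\bar u=-Rw$, $\bar c=R\sigma$, and
$$v=1-w,\quad \Sigma=\sigma^2,\quad \Delta=v^2-\Sigma,\quad A=3w-\ell a,$$
$$p=v+aw,\quad q=v+A,\quad Q=vq-p.$$
With $G=1+\bar u'=v-\dot w$ and $F=\bar c'=\sigma+\dot\sigma$, equations (1.2) become
$$vG+\ell\sigma F=p,\qquad \sigma G+\ell vF=\sigma q. \tag{2.1}$$
For $\Delta\ne0$ this gives $F=\sigma Q/(\ell\Delta)$ and $G=q-vQ/\Delta$. Equivalently,
$$\Delta\,(\dot w,\dot\Sigma)=\mathcal X:=\big(A(\Sigma-f_1),\ 2\Sigma(\Sigma-f_2)\big),\qquad f_1=v^2-\frac{vQ}A,\quad f_2=v^2-\frac Q\ell. \tag{2.2}$$
The field $\mathcal X$ is polynomial, because $Af_1=wv(v+a)$.

Parametrize the speed by
$$a=\frac{2m}{(1+m)(\ell+m)},\qquad 0<m\le m_*:=\min\{\sqrt\ell,\ \ell/\sqrt3\}.$$
As $m$ increases, $a$ increases from $0$ to $r_*-1<1$. Put
$$w_0=\frac{\ell a}3,\qquad w_2=\frac m{1+m},\qquad w_3=\frac\ell{\ell+m},\qquad w_5=\frac{\ell r}{\ell+3}.$$
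Direct calculation gives
$$Q=2(w-w_2)(w_3-w),\qquad D:=f_1-f_2=\frac{2(\ell+3)}{\ell A}(w_2-w)(w_3-w)(w_5-w), \tag{2.3}$$
$$w_3-w_2=\frac{\ell-m^2}{(1+m)(\ell+m)},\qquad w_5-w_2=\frac{\ell^2-3m^2}{(\ell+3)(1+m)(\ell+m)}. \tag{2.4}$$
Also $w_0=\frac23w_2w_3<w_2$. The sonic point is $P=(w_2,v_2^2)$, where $v_2=1-w_2$.

**Lemma 4 (the interior orbit).** *For $0<m\le m_*$ there is a solution of (1.2), analytic at $y=0$, whose orbit is a decreasing graph $\Sigma=\Sigma_{\rm in}(w;m)$ over $(w_0,w_2)$ ending at $P$. On it, $\dot w>0$ and $v^2<f_2<\Sigma<f_1$. The function $\Sigma_{\rm in}$ is jointly analytic near each such $(w,m)$, including $m=m_*$.*

*If $m<m_*$, then $P$ is a source of $\mathcal X$ with eigenvalues $0<\mu_1<\mu_2$. The orbit is tangent to the $\mu_1$-direction, which is not vertical. It reaches $P$ at a finite radius, normalized to $R=1$, where $\dot w$ has a positive limit and $\dot\Delta\to\mu_1$.*

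*Proof.* With $\zeta=1/\Sigma$, the system is
$$\dot w=-A+vK,\qquad \dot\zeta=2\zeta(1-K/\ell),\qquad K=\frac{Q\zeta}{v^2\zeta-1}. \tag{2.5}$$
The point $(w_0,0)$ is a saddle with eigenvalues $-3$ and $2$. Its unstable manifold
$$w=w_0-\tfrac15(vQ)(w_0)\,\zeta+O(\zeta^2)$$
is analytic and depends analytically on $a$. Linearizing the flow on it shows that $\zeta/R^2$ is a positive analytic function of $R^2$. Hence $Z$ is analytic at $0$.

On $(w_0,w_2)$ we have $Q<0$, $D>0$ and $f_2'=-2v-Q'/\ell<0$. For small $R$ we have $\dot w>0>\dot\Sigma$ and $\Delta<0$. So the orbit starts in the region
$$\{w_0<w<w_2,\ f_2<\Sigma<f_1\},$$
throughout which these signs hold. On the upper boundary, $\Sigma-f_1$ has derivative $\dot\Sigma<0$. On the lower boundary, $\Sigma-f_2$ has derivative $-f_2'\dot w>0$. The orbit therefore stays in the region. It is monotone, and $P$ is the only zero of $\mathcal X$ in the closure, so it converges to $P$. Joint analyticity follows from analytic dependence along compact pieces of the orbit.

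Let $m<m_*$. At $P$ we have $f_1'<f_2'<-2v$, and
$$d\mathcal X=\begin{pmatrix}-Af_1'&A\\-2\Sigma f_2'&2\Sigma\end{pmatrix},\qquad \det d\mathcal X=-2A\Sigma D'. \tag{2.6}$$
All entries and the determinant are positive. So $0<\mu_1<\mu_2$, the $\mu_2$-direction has positive slope, and the $\mu_1$-direction has a finite slope $s_1<0$. The second row gives $2\Sigma(s_1-f_2')=\mu_1s_1$, whence $s_1<-2v_2$.

A decreasing orbit must be tangent to the $\mu_1$-direction. Along it,
$$A(\Sigma-f_1)\sim\mu_1(w-w_2),\qquad \Delta\sim(-2v_2-s_1)(w-w_2).$$
The remaining claims follow. ∎

The next property is known for the profiles of [1, 3]. We give a short proof for all $m<m_*$.

**Lemma 5 (interior repulsivity).** *If $m<m_*$, the solution of Lemma 4 satisfies $\Lambda>0$ on $[0,1]$.*

*Proof.* Here $F\ge0$ and $G\le v$, so $\Lambda=G-F$. This equals $1-w_0>0$ at $R=0$ and $\mu_1/(2v_2)>0$ at $R=1$.

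For $0<R<1$ put $M=\sigma/v>1$. By (2.1),
$$\ell\Delta(G-F)=v\big[p(\ell+M)-vqM(\ell M+1)\big].$$
Since $\Delta<0$, the sign of $G-F$ is that of $\Xi=h(M)-\psi(w)$, where
$$h(M)=\log\frac{M(\ell M+1)}{\ell+M},\qquad \psi(w)=\log\frac p{vq}.$$
The function $h$ is concave, and $h(1)=0$. The function $\psi$ is convex on $(w_0,w_2]$, because $\psi'=a/(pv)-2/q$, where $p$ and $v$ decrease and $q$ increases. Moreover $\psi(w_2)=0$, and $\psi>0$ on $(w_0,w_2)$.

Suppose $G-F$ has a first zero in $(0,1)$. There $h(M)=\psi$, $\dot M=-F(M-1)/v$ and $\dot w=v-F$. Concavity and convexity give
$$(M-1)h'(M)\le\psi,\qquad -\psi'\ge\frac{\psi}{w_2-w}.$$
By (2.1) and $Q(w_2)=0$,
$$F=\frac p{v+\ell\sigma}<\frac{1+aw_2/v_2}{1+\ell}=\frac{v_2+A(w_2)}{1+\ell}<v_2.$$
The last inequality holds because $A-\ell v=(\ell+3)(w-w_5)$. Thus $F<v$ and $v-F>w_2-w$. Hence
$$\dot\Xi=-\frac Fv(M-1)h'(M)-\psi'(v-F)>-\psi+\psi=0.$$
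This is impossible at a first zero. ∎

Call $m\in(0,m_*)$ *regular* if $\Sigma_{\rm in}(\cdot\,;m)$ extends analytically across $w_2$.

**Lemma 6.** *The set of regular $m$ contains no interval.*

*Proof.* **A criterion for regularity.** Let $\Phi_z$ be the complex-time flow of $\mathcal X$. Let $\mathbf p$ be a point of the interior orbit close to $P$. Its backward orbit stays close to the source $P$. So $\Phi_z(\mathbf p)$ is bounded and holomorphic for $\operatorname{Re}z\le0$, $|\operatorname{Im}z|\le4\pi/\mu_1$. The required closeness is locally uniform in $m$. We claim that
$$m\text{ is regular}\iff\Phi_{2\pi i/\mu_1}(\mathbf p)=\mathbf p. \tag{2.7}$$

If $m$ is regular, $\mathcal X$ restricts to the complexified graph. The restriction is a one-dimensional holomorphic field with a simple zero of multiplier $\mu_1$. It is linearizable, so $\Phi_z(\mathbf p)$ has period $2\pi i/\mu_1$ for $\operatorname{Re}z\ll0$. The identity theorem gives the equality in (2.7).

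Conversely, that equality makes $\Phi_z(\mathbf p)-P$ a bounded holomorphic function of $e^{\mu_1z}$ on a punctured disc. It extends to the centre with value $0$. Its first nonzero Taylor coefficient, of order $n$, is an eigenvector of (2.6) with eigenvalue $n\mu_1$. Tangency to the $\mu_1$-direction forces $n=1$. This direction is not vertical, so the orbit lies on an analytic graph. This proves (2.7).

Locally we may choose $\mathbf p$ analytic in $m$. By (2.7), the regular set is locally the zero set of a real-analytic map. If it contains an interval, it is therefore all of $(0,m_*)$. Suppose this is so.

**The limit $m\to0$.** In the variables $(\omega,\Sigma)$, with $\omega=w/a$, the field $\mathcal X$ is polynomial in $(\omega,\Sigma,a)$. At $a=0$ it equals
$$\big((3\omega-\ell)\Sigma-\omega,\ 2\Sigma(\Sigma-1)\big).$$
The point $P$ tends to $(\ell/2,1)$, a source with double eigenvalue $2$. Thus $\mu_1\to2$, and the closeness required in (2.7) is uniform as $m\to0$ in these variables.

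In the variables $(\omega,\zeta)$, system (2.5) is also analytic at $a=0$ for $\zeta<1$. So the interior orbit converges on $0\le\zeta<1$ to the analytic solution of
$$2\zeta(1-\zeta)\frac{d\omega}{d\zeta}=\ell-3\omega+\zeta\omega,$$
which is
$$\omega(\zeta)=\sum_{n\ge0}\frac{\ell\,\zeta^n}{(2n+1)(2n+3)}.$$
As $\zeta\uparrow1$, we have $\omega\to\ell/2$ and $d\omega/d\zeta\to\infty$.

Take $\mathbf p$ at a fixed value of $\zeta$ slightly below $1$, and let $m\to0$ in (2.7). The limiting orbit has period $\pi i$, so it is a holomorphic function of $e^{2z}$ near $0$. On this orbit $1-\zeta$ is a nonzero constant times $e^{2z}$. Hence $\omega(\zeta)$ is analytic at $\zeta=1$, a contradiction. ∎

## 3. Proof of Theorem 2

### Step 1. Coordinates near the critical speed

Let $w_s=w_5$ if $\ell\le3$, and $w_s=w_3$ if $\ell>3$. Put
$$\xi=w_s-w,\qquad b=w_s-w_2.$$
By (2.4), $b$ is an analytic coordinate for $m$ near $m_*$, and $b>0$ corresponds to $m<m_*$.

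Let $j=1$ if $\ell\neq3$ and $j=2$ if $\ell=3$. When $\ell=3$, (2.4) gives $w_3-w_2=2b$. In all cases, therefore,
$$D=\kappa(\xi,b)\,\xi(\xi^j-b^j)/j,$$
with $\kappa$ analytic near $(0,0)$ and $\kappa(0,0)>0$.

Write $\Sigma=f_1-\eta D$, and introduce $\tau$ by $d\xi/d\tau=\xi(\xi^j-b^j)/j$. The equation for orbits of $\mathcal X$ becomes
$$\frac{d\eta}{d\tau}=H(\eta,\xi,b):=\frac1\kappa\Big[-f_1'+\eta D'-\frac2A(f_1-\eta D)\Big(\frac1\eta-1\Big)\Big]. \tag{3.1}$$
At $\xi=b=0$ we have $D=D'=0$, $f_1>0$ and $f_1'=f_2'<0$. So $H(\cdot,0,0)$ is increasing on $(0,\infty)$. It has one zero $\eta_*\in(0,1)$, where its derivative is some $\mu>0$.

With $\theta=\eta-\eta_*$, write (3.1) as
$$\theta_\tau=\mu\theta+\mathcal G(\theta,\xi,b). \tag{3.2}$$
Choose a small $\vartheta<\min\{\eta_*,1-\eta_*\}$, and then $\delta_0>0$, so that for complex $|\theta|\le\vartheta$ and $|\xi|,|b|\le\delta_0$,
$$|\mathcal G|\le\mu\vartheta/4,\qquad |\partial_\theta\mathcal G|\le\mu/4. \tag{3.3}$$

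For $b=0$, the interior orbit has $0<\eta<1$, and we may take $\xi=(-\tau)^{-1/j}$. Given $\epsilon>0$, for small $\xi$ the function $H$ is negative on $(0,\eta_*-\epsilon]$ and positive on $[\eta_*+\epsilon,1]$. On both sets it is bounded away from $0$. Following (3.1) backward in $\tau$, we obtain
$$\theta\to0\quad\text{as }\xi\downarrow0\text{ on the interior orbit with }b=0. \tag{3.4}$$

### Step 2. Complex time and a complex parameter

For $\operatorname{Re}k>k_0$ set $b=k^{-1/j}$, using the principal branch. The equation for $\xi$ has the solution
$$\xi_k(\tau)=\big[k(1-e^{\tau/k})\big]^{-1/j}.$$
For a large $L$, let $\Gamma$ be the segment from $-L$ to $iL$ followed by the ray $iL+[0,\infty)$. For real $k$ define
$$\mathcal S_k=\{0\le\operatorname{Im}\tau\le\pi k,\ \operatorname{Im}\tau\ge\min(L,\operatorname{Re}\tau+L)\},$$
$$\mathcal W_k=\{0\le\operatorname{Im}\tau\le\pi k,\ \operatorname{Re}\tau+\operatorname{Im}\tau\le-L\}\subset\mathcal S_k.$$
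We take $k_0\gg L$. The root defining $\xi_k$ is the principal one at $\tau=-L$, and is continued from there.

We have $|1-e^z|\gtrsim\min\{1,\operatorname{dist}(z,2\pi i\mathbb Z)\}$. The contour $\Gamma$ is at distance at least $L/\sqrt2$ from $2\pi ik\mathbb Z$, because the nonzero points of that set have $|\operatorname{Im}|\ge2\pi k_0$. The same distance bound holds for $\mathcal S_k$ when $k$ is real. Hence $|\xi_k|^j\lesssim1/L$ on these sets, uniformly in $k$.

For real $k$, the ray $(-\infty,-L]$ parametrizes an interval of $w$ ending at $w_2$ from the left. The line $\operatorname{Im}\tau=\pi k$ parametrizes the whole interval $(w_2,w_s)$.

Fix $L$ so large that $|\xi_k|\le\delta_0$, and that the orbit in (3.4) has $|\theta|\le\vartheta/4$ at $\xi=L^{-1/j}$. Let $\theta_0(k)$ be the value of $\theta$ on the interior orbit at $\xi=\xi_k(-L)$. As $|k|\to\infty$, $(\xi_k(-L),b)\to(L^{-1/j},0)$. By the joint analyticity in Lemma 4, for large $k_0$ the function $\theta_0$ extends holomorphically to $\operatorname{Re}k>k_0$, with $|\theta_0|\le\vartheta/2$ and $|b|\le\delta_0$.

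We now construct two solutions of (3.2).

*The separatrix.* On $\Gamma$, solve
$$\theta_{\rm sep}(\tau)=-\int_\tau^{+\infty}e^{\mu(\tau-\tau')}\,\mathcal G\big(\theta_{\rm sep}(\tau'),\xi_k(\tau'),b\big)\,d\tau'. \tag{3.5}$$
Along the path $|d\tau'|\le\sqrt2\,d\operatorname{Re}\tau'$, so the kernel has $L^1$ norm at most $\sqrt2/\mu$. By (3.3), the right side is a contraction on $\{\sup|\theta|\le\vartheta\}$. The iterates are holomorphic in $k$ and converge uniformly. Therefore
$$E(k):=\theta_0(k)-\theta_{\rm sep}(-L)\quad\text{is bounded and holomorphic on }\operatorname{Re}k>k_0. \tag{3.6}$$

For real $k$, the same contraction works for functions continuous on $\mathcal S_k$ and holomorphic inside. Indeed, each point can be joined to $+\infty$ within $\mathcal S_k$ by a path with slopes $1$ and $0$. By Cauchy's theorem the integral does not depend on the path. By uniqueness, this solution extends the one on $\Gamma$.

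On the line $\operatorname{Im}\tau=\pi k$, equation (3.5) has real coefficients, so $\theta_{\rm sep}$ is real there. It defines a real orbit $\Sigma_{\rm sep}(w)$ with
$$f_1<\Sigma_{\rm sep}<f_2<v^2\qquad\text{on }(w_2,w_s). \tag{3.7}$$
Here we used $D<0<Q$ on this interval. This orbit is decreasing and joins $P$ to the equilibrium $P_s=(w_s,f_1(w_s))$.

*The continued interior orbit.* For real $k$, solve on the convex set $\mathcal W_k$
$$\theta_{\rm in}(\tau)=e^{\mu(\tau+L)}\theta_0(k)+\int_{-L}^\tau e^{\mu(\tau-\tau')}\,\mathcal G(\theta_{\rm in},\xi_k,b)\,d\tau',$$
integrating along segments. This is again a contraction on $\{\sup|\theta|\le\vartheta\}$, since $\frac12+\frac{\sqrt2}4<1$. The solution is holomorphic inside $\mathcal W_k$. On $(-\infty,-L]$ it is the interior orbit.

### Step 3. The mismatch

For real $k$ let $\tau_k=-L-\pi k+i\pi k$, the upper corner of $\mathcal W_k$. Put
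$$\mathfrak m(k)=\theta_{\rm in}(\tau_k)-\theta_{\rm sep}(\tau_k).$$

**Lemma 7.** *If $\mathfrak m(k)$ is real, the corresponding $m$ is regular. If $\mathfrak m(k)<0$, the continuation of $\Sigma_{\rm in}$ past $w_2$ lies below $\Sigma_{\rm sep}$.*

*Proof.* If $\mathfrak m(k)$ is real, so is $\theta_{\rm in}(\tau_k)$. By uniqueness for (3.2), $\theta_{\rm in}$ is then real on the whole upper edge of $\mathcal W_k$. It is also real on the lower edge.

As a function of $e^{\tau/k}$, it is bounded and holomorphic on an upper half-disc, and real on the punctured diameter. By Schwarz reflection and removal of the singularity, it is holomorphic on the disc. Since $e^{\tau/k}=1-(b/\xi)^j$ is an analytic coordinate at $w=w_2$, the parameter $m$ is regular.

The continuation to $w>w_2$ is given by $\theta_{\rm in}$ on the upper edge. There $\Sigma_{\rm in}-\Sigma_{\rm sep}=-D(\theta_{\rm in}-\theta_{\rm sep})$, which has the sign of $\mathfrak m(k)$. ∎

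**Lemma 8.** *There are arbitrarily large real $k$ with $\mathfrak m(k)\in(-\infty,0)$.*

*Proof.* The difference $\theta_{\rm in}-\theta_{\rm sep}$ solves a linear equation with coefficient $\mu+g_k(\tau)$. Here $g_k$ is the average of $\partial_\theta\mathcal G$ between the two solutions, so $|g_k|\le\mu/4$. Integrating along the segment from $-L$ to $\tau_k$ gives
$$\mathfrak m(k)=E(k)e^{I(k)},\qquad I(k)=\int_{-L}^{\tau_k}(\mu+g_k)\,d\tau.$$
The function $I$ is continuous, and
$$\operatorname{Im}I(k)\ge\mu\pi k\,(1-\sqrt2/4)\ge\mu\pi k/2. \tag{3.8}$$

If $E\equiv0$, Lemma 7 makes every $m<m_*$ near $m_*$ regular, contradicting Lemma 6. So one of the two functions $E(k)\pm\overline{E(\bar k)}$ is not identically zero. Call it $E_1$. By (3.6), it is bounded and holomorphic on a half-plane. By the Blaschke condition, its real zeros $k_i\ge k_0+1$ satisfy $\sum1/k_i<\infty$. The number $n(k)$ of these zeros below $k$ is therefore $o(k)$.

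Suppose that $\mathfrak m(k)\notin(-\infty,0)$ for all large $k$. Consider an interval of such $k$ on which $E_1\ne0$. There $E$ stays in an open half-plane bounded by a coordinate axis, and $\mathfrak m$ stays in $\mathbb C\setminus(-\infty,0]$. Their continuous arguments oscillate by at most $\pi$ and $2\pi$ respectively. So $\operatorname{Im}I$ oscillates by at most $3\pi$ on the interval and, by continuity, on its closure.

Summing over these intervals gives
$$\operatorname{Im}I(k)\le C+3\pi n(k)=o(k),$$
contradicting (3.8). ∎

### Step 4. The global profile

Take $k$ as in Lemma 8. On the analytic graph $\Sigma_{\rm in}$, the expression $\dot w=A(\Sigma-f_1)/\Delta$ is a quotient of analytic functions with simple zeros at $w_2$. It is positive there by Lemma 4. So the solution continues analytically through $R=1$. By Lemma 7 it enters
$$\mathcal T=\{w\le w_2,\ 0<\Sigma<v_2^2\}\cup\{w_2<w<w_s,\ 0<\Sigma<\Sigma_{\rm sep}(w)\}.$$
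By (2.3) and (3.7), $\Sigma<\min\{v^2,f_2\}$ on $\mathcal T$. Thus $\Delta>0$ there, the solution follows $\mathcal X$ forward, and $\Sigma$ decreases.

The forward orbit stays in $\mathcal T$. It cannot return to the level $v_2^2$. It cannot meet the orbit $\Sigma_{\rm sep}$, the equilibrium $P_s$, or the invariant line $\Sigma=0$. On $w=w_s$ below $P_s$, the field points to the left. The orbit is also bounded, since the first component $A\Sigma-wv(v+a)$ of $\mathcal X$ is positive for $w\ll0$.

Suppose $\Sigma$ had a positive limit. Then the limit set would lie in $\overline{\mathcal T}\cap\{\Sigma=f_2<v_2^2\}=\{P_s\}$. Formula (2.6) also holds at $P_s$, where $D'>0$. So $P_s$ is a saddle, and its stable direction is not vertical. Only one orbit converges to it from the left, namely $\Sigma_{\rm sep}$. This is a contradiction.

Hence $\Sigma\to0$. Since $v\ge1-w_s>0$, the first component of $\mathcal X$ then forces $w\to0$. Consequently $\Delta\to1$ and $R\to\infty$. Near $(w,\sigma)=(0,0)$ the system is analytic, with
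$$\dot w=-rw+O(w^2+\sigma^2),\qquad \dot\sigma=-\sigma\big(r+O(|w|+\sigma^2)\big).$$
It follows that $\sigma\approx R^{-r}$, and that $(R\partial_R)^n(w,\sigma)=O(R^{-r})$ for all $n\ge0$. This is (A1).

Property (A2) holds because $R+\bar u-\bar c=R(v-\sigma)$ and $v,\Delta>0$ for $R>1$. Property (A3) is Lemma 5. Finally, $r\uparrow r_*$ as $k\to\infty$. Theorem 2 is proved. ∎

## 4. Proof of Theorem 3

For $z=(u,\varsigma)\in\mathbb R^3\times\mathbb R$ and $\xi\in\mathbb R^3$ define the symmetric matrices
$$\mathsf J(\xi)=\begin{pmatrix}0&\xi\\ \xi^{\mathsf T}&0\end{pmatrix},\qquad \mathsf B(z,\xi)=(u\cdot\xi)I+\frac\varsigma\ell\,\mathsf J(\xi).$$
Write $\mathsf B(z,\nabla)=\sum_k\mathsf B(z,e_k)\partial_k$. With $z=(u,\ell c)$, system (1.1) is
$$\partial_tz+\mathsf B(z,\nabla)z=(\rho^{-1}\mathcal Au,0).$$

We use the standard local theory [10, 11]. Data with $z-z_b\in H^\infty$ and $\inf\rho>0$ have a unique smooth solution, which depends continuously on the data. It continues as long as $\|z-z_b\|_{H^4}+\|1/\rho\|_{L^\infty}$ stays bounded.

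Take $T$ so small that $\lambda_0:=\lambda(0)\le\min\{1,\varrho/3\}$. All constants are independent of $T$. Put $s=-\log\lambda$, so that $ds=\lambda^{-r}dt$, and let $s_0=-\log\lambda_0$. Set
$$f=z-z_*,\qquad Y_i(y,s)=\lambda^af(x_i+\lambda y,t)\quad\text{for }y\in B_2:=B(0,2),\qquad Y=(Y_i)_{i\le J}.$$

### 4.1. Weights

Choose a smooth nondecreasing $d_0(R)$ equal to $1$ on $[0,2]$ and to $R$ on $[3,\infty)$. Choose a smooth bounded $\phi(R)$ with $\phi=0$ on $[0,1]$, $\phi'>0$ on $(1,\infty)$, and $\phi'=R^{-1-r}$ on $[2,\infty)$.

With $R_i=|x-x_i|/\lambda$, replace $d$ by the equivalent smooth weight below, and define $\phi_*$:
$$d=\sum_i\chi_i\lambda\,d_0(R_i)+1-\sum_i\chi_i,\qquad \phi_*=\sum_i\chi_i\phi(R_i).$$
Then
$$\lambda\le d\lesssim1,\qquad |\nabla d|+d|\nabla\phi_*|\lesssim1,\qquad |\nabla^nz_*|\lesssim_n d^{-a-n},\qquad c_*\approx d^{-a}.$$

Sobolev's inequality on balls of radius comparable to $d$ gives
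$$|\nabla^nf|\lesssim d^{\,\varepsilon-a-n}\|f\|_t\qquad(n\le N-2). \tag{4.1}$$
For a fixed real $p$ let $I_n=\int d^{\,p+2n}|\nabla^nf|^2$. Integration by parts gives $I_n\lesssim I_{n-1}^{1/2}(I_n+I_{n+1})^{1/2}$. Hence, for every $\epsilon>0$,
$$I_n\le\epsilon I_N+C_\epsilon I_0\qquad(n<N). \tag{4.2}$$

Fix $\kappa$ so large that
$$\Lambda_\kappa:=\Lambda-\frac{d_0'}{d_0}(R+\bar u+\bar c)+\kappa\phi'(R+\bar u-\bar c)\gtrsim\langle R\rangle^{-r}. \tag{4.3}$$
To see that this is possible, use (A3) to choose $R_1\in(1,2)$ with $\Lambda>0$ on $[0,R_1]$. On that interval $d_0'=0$ and the last term is nonnegative. On $[R_1,\infty)$, the first two terms sum to $O(R^{-r})$ by (A1), while $\phi'(R+\bar u-\bar c)\gtrsim R^{-r}$ by (A1) and (A2).

Below, $|\nabla^nf|$ is the Euclidean norm of the full tensor of derivatives.

**Lemma 9.** *For smooth $V=(u,\varsigma)$ and $n\ge1$, pointwise,*
$$|\nabla^nV|^2+\sum_{i,k}\big\langle\mathsf B(\partial_iZ,e_k)\,\partial_k\nabla^{n-1}V,\ \partial_i\nabla^{n-1}V\big\rangle\ge\Big(\Lambda-\frac{|\bar c'|}{2n}\Big)|\nabla^nV|^2.$$

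*Proof.* The gradient of $\bar u\,y/R$ is symmetric, with eigenvalues $\bar u'$ and $\bar u/R$. This accounts for the minimum in $\Lambda$. The terms containing $\mathsf J$ are bounded in absolute value by
$$|\bar c'|\,|\nabla^n\varsigma|\,\big(|\nabla^nu|+|\nabla^{n-1}\operatorname{div}u|\big).$$
For a multi-index $\beta$ with $|\beta|=n-1$ we have $\sum_i(\beta_i+1)=n+2$. By Cauchy–Schwarz,
$$|\nabla^{n-1}\operatorname{div}u|^2=\sum_{\beta}\frac{(n-1)!}{\beta!}\Big|\sum_i\partial^{\beta+e_i}u_i\Big|^2\le\frac{n+2}n\sum_{i,\beta}\frac{n!}{(\beta+e_i)!}|\partial^{\beta+e_i}u_i|^2\le\frac{n+2}n|\nabla^nu|^2.$$
Since $\frac12\big(1+\sqrt{1+2/n}\big)\le1+\frac1{2n}$, the lemma follows. ∎

### 4.2. The global energy estimate

**Lemma 10.** *For large $N$ there are $\eta\in(0,1]$ and an energy $\mathcal E\approx\|f\|_t^2$ such that, while $\|f\|_t\le\eta$, we have $c_*/2\le c\le2c_*$ and*
$$\frac{d\mathcal E}{ds}\le C\lambda^\varepsilon+C\lambda^{-2\varepsilon}\|Y\|_{L^2(B_2)}^2. \tag{4.4}$$

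*Proof.* Take $N\ge5$. The bounds on $c$ follow from (4.1) for small $\eta$. Write $f_u$ for the velocity part of $f$. The equation for $f$ is
$$\partial_tf+\mathsf B(z_*,\nabla)f+\mathsf B(f,\nabla)z_*=\mathcal F,$$
$$\mathcal F=\mathcal R-\mathsf B(f,\nabla)f+(\rho^{-1}\mathcal Au_*+\rho^{-1}\mathcal Af_u,\,0),\qquad \mathcal R=-\partial_tz_*-\mathsf B(z_*,\nabla)z_*.$$
Put $p=2a-2\varepsilon-3$ and, with $\kappa_0$ to be chosen,
$$W_N=d^{\,p}(de^{-\kappa\phi_*})^{2N},\qquad W_0=d^{\,p}e^{-2\kappa_0\phi_*},\qquad \mathcal D_n=\int d^{\,p-r+2n}|\nabla^nf|^2.$$
For $n\in\{0,N\}$ put
$$E_n=\tfrac12\int W_n|\nabla^nf|^2,\qquad S_n=\int W_n\nabla^n\mathcal F\cdot\nabla^nf.$$

**Linear terms.** Differentiate $N$ times and integrate by parts:
$$\begin{aligned}\frac{dE_N}{dt}\le{}&\frac12\int\big\langle(\partial_tW_N+\mathsf B(z_*,\nabla W_N))\nabla^Nf,\nabla^Nf\big\rangle\\&-N\int W_N\sum_{i,k}\big\langle\mathsf B(\partial_iz_*,e_k)\partial_k\nabla^{N-1}f,\partial_i\nabla^{N-1}f\big\rangle\\&+C\int W_Nd^{-r}|\nabla^Nf|^2+C_N\sum_{n<N}(\mathcal D_n\mathcal D_N)^{1/2}+S_N.\end{aligned}$$
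The constant $C$ does not depend on $N$. In $B(x_i,\varrho)$, with $\omega=\log(de^{-\kappa\phi_*})$,
$$\partial_t\omega+\mathsf B(z_*,\nabla\omega)=\lambda^{-r}\Big[-1+\Big(\frac{d_0'}{d_0}-\kappa\phi'\Big)\big(R+\bar u+\bar c\,\mathsf J(y/R)\big)\Big].$$
The corresponding expression for $\log d$ is $O(d^{-r})$, and $\mathsf J(y/R)$ has norm $1$. By Lemma 9, the first three integrands in these balls therefore sum to at most
$$\big(-N\lambda^{-r}\Lambda_\kappa+Cd^{-r}\big)W_N|\nabla^Nf|^2,$$
again with $C$ independent of $N$. By (4.3), $\lambda^{-r}\Lambda_\kappa\gtrsim d^{-r}$.

Outside the balls, $d\approx1$. The coefficients and the first derivatives of $\log W_N$ are bounded there, uniformly in time. In particular $\partial_t\phi(R_i)=|x-x_i|^{-r}$. Taking $N$ large and using (4.2), we obtain, for some $c_N>0$,
$$\frac{dE_N}{dt}\le-c_N\mathcal D_N+C\mathcal D_0+C\|f\|_t^2+S_N.$$
From now on constants may depend on $N$.

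At order zero, the integrand in the balls is at most
$$\big(Cd^{-r}-\kappa_0\lambda^{-r}\phi'(R+\bar u-\bar c)\big)W_0|f|^2,$$
with $C$ independent of $\kappa_0$. For large $\kappa_0$ this is at most $-d^{-r}W_0|f|^2$ where $R\ge2$. Hence, for some $c_0>0$,
$$\frac{dE_0}{dt}\le-c_0\mathcal D_0+C\lambda^{-r-2\varepsilon}\|Y\|^2_{L^2(B_2)}+C\|f\|_t^2+S_0.$$

Let $\mathcal E=E_N+C_1E_0$, with $C_1$ large enough to absorb $\mathcal D_0$. By (4.2), $\mathcal E\approx\|f\|_t^2$. Since $\|f\|_t\le1\le\lambda^{\varepsilon-r}$, it remains to prove
$$S_n\le C\lambda^{\varepsilon-r}\qquad(n=0,N).$$

**The residual.** $\mathcal R$ vanishes in the balls $B(x_i,\varrho)$ and outside a fixed compact set. It is uniformly bounded with all its spatial derivatives. So it contributes $O(1)$.

**The quadratic term.** Integrate by parts in the term with $n+1$ derivatives. The resulting coefficient is $O(|\nabla f|+|f|/d)=O(d^{\,\varepsilon-r})$, by (4.1). The other terms are products $\nabla^if\,\nabla^{N+1-i}f$ with $1\le i\le N$. One factor has order at most $(N+1)/2\le N-2$, so (4.1) applies to it. The total contribution is $O(\lambda^{\varepsilon-r})$.

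**The viscous terms** (when $\nu>0$). Let $\mathfrak f=\sum_{i\le N}d^{\,a+i}|\nabla^if|$, so that $\int d^{-2\varepsilon-3}\mathfrak f^2\lesssim1$. Apply the chain rule to $\rho^{-1}=c^{-\ell}$. In each product at most one factor has order above $N-2$. Hence
$$|\nabla^i\rho^{-1}|\lesssim d^{\,a\ell-i}\quad(i\le N-2),\qquad |\nabla^i\rho^{-1}|\lesssim d^{\,a\ell-i}(1+\mathfrak f)\quad(i\le N).$$
Moreover,
$$d^{\,a\ell-2}=d^{\,\delta-r}\lesssim d^{\,2\varepsilon-r}\le\lambda^{2\varepsilon-r}. \tag{4.5}$$

The term $\rho^{-1}\mathcal Au_*$ is supported in a fixed compact set $K$. Its $n$-th derivatives are $O(d^{\,2\varepsilon-r-a-n}(1+\mathfrak f))$. Thus
$$\|\rho^{-1}\mathcal Au_*\|_t^2\lesssim\int_Kd^{\,2\varepsilon-2r-3}\,dx+\lambda^{4\varepsilon-2r}\lesssim\lambda^{2\varepsilon-2r},$$
which suffices.

For $\rho^{-1}\mathcal Af_u$, consider first the terms with at most one derivative on $\rho^{-1}$. After one integration by parts they contribute at most
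$$-\nu\int W_n\rho^{-1}|\nabla^{n+1}f_u|^2+C\int W_nd^{\,a\ell-1}|\nabla^nf_u||\nabla^{n+1}f_u|\le C\int W_nd^{\,a\ell-2}|\nabla^nf|^2.$$
The terms with $i\ge2$ derivatives on $\rho^{-1}$ satisfy
$$|\nabla^i\rho^{-1}|\,|\nabla^{N+2-i}f|\lesssim d^{\,a\ell-2-a-N}\,\mathfrak f.$$
For $i\ge N-1$ this uses (4.1) on the second factor, whose order is at most $3$. By (4.5), both groups of terms contribute at most $C\lambda^{2\varepsilon-r}$. ∎

### 4.3. The linear flow in the core

Let $n=N-2$. On $B_2$, each $Y_i$ satisfies
$$\partial_sY_i=\mathcal LY_i+\mathcal N_i,\qquad \mathcal LV=-aV-y\cdot\nabla V-\mathsf B(Z,\nabla)V-\mathsf B(V,\nabla)Z.$$
Here $\mathcal N_i$ is the sum of $-\mathsf B(Y_i,\nabla)Y_i$ and the rescaled viscous term, which carries the factor $\lambda^\delta$. While $\|f\|_t\le\eta$, we have $\|Y\|_{H^N(B_2)}\lesssim\lambda^\varepsilon$, and the rescaled density is bounded below. So
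$$\|\mathcal N\|_{H^n(B_2)}\lesssim\lambda^{2\varepsilon}. \tag{4.6}$$

By (A2), the boundary matrix $R+\bar u+\bar c\,\mathsf J(y/R)$ is positive on $\partial B_2$. The boundary terms in the energy estimates for $\partial_sV=\mathcal LV$ therefore have the favourable sign. In particular, solutions are unique without any boundary condition, and $\|V(s)\|_{L^2}\le e^{Cs}\|V(0)\|_{L^2}$.

For existence, extend the data to $\mathbb R^3$, cut off the coefficients outside $B_2$, solve the symmetric hyperbolic system, and restrict. This defines a strongly continuous semigroup $e^{s\mathcal L}$ on $H^n(B_2)$. By uniqueness, Duhamel's formula holds.

On $B_2$ we have $d_0=1$. Put $e_n=\int_{B_2}e^{-2n\kappa\phi}|\nabla^nV|^2$. The computation in Lemma 10 gives
$$\frac{de_n}{ds}\le-(c_1n-C)e_n+C_n\|V\|_{H^{n-1}}\|V\|_{H^n},$$
with $c_1>0$ and $C$ independent of $n$. For large $N$, interpolation yields $de_n/ds\le-4e_n+C\|V\|_{L^2}^2$. Hence
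$$\|e^{s\mathcal L}V\|_{H^n}\le Ce^{-2s}\|V\|_{H^n}+C_s\|V\|_{L^2}.$$
The embedding $H^n(B_2)\subset L^2(B_2)$ is compact. So for each $s$, the last term is at most $e^{-2s}\|V\|_{H^n}$ on a closed subspace of finite codimension. The essential growth bound of the semigroup is therefore at most $-2$.

We use the following standard fact [12, Corollary IV.2.11 and Theorem V.3.1]. If $-\beta$ exceeds the essential growth bound, the spectrum of the generator in $\{\operatorname{Re}\ge-\beta\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. On the complementary spectral subspace the growth bound is less than $-\beta$.

Choose $\beta\in(\varepsilon,2\varepsilon)$ so that no eigenvalue has real part $-\beta$. On $\mathcal H=H^n(B_2;\mathbb R^4)^J$ we obtain a real projection $\Pi$ that commutes with the semigroup and has finite-dimensional range $\mathcal H_u$. It has two properties:

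* $e^{s(\mathcal L+\beta)}$ decays exponentially on $\ker\Pi$.
* All eigenvalues of $\mathcal L+\beta$ on $\mathcal H_u$ have positive real part. So, for a suitable inner product, $\langle(\mathcal L+\beta)\zeta,\zeta\rangle\ge c_2|\zeta|^2$ on $\mathcal H_u$, with $c_2>0$.

Restrictions of functions in $C_c^\infty(B(0,3))$ are dense in $H^n(B_2)$. So there is a linear map
$$\Psi:\mathcal H_u\to C_c^\infty(B(0,3);\mathbb R^4)^J\qquad\text{with}\qquad\Pi(\Psi\zeta|_{B_2})=\zeta.$$
Define
$$h_\zeta(x)=\lambda_0^{\varepsilon-a}\sum_i(\Psi\zeta)_i\Big(\frac{x-x_i}{\lambda_0}\Big),\qquad V_T=\{h_\zeta:\zeta\in\mathcal H_u\}.$$
By scaling, $\|h_\zeta\|_{t=0}\lesssim|\zeta|$.

### 4.4. Choice of the data

Set $\mathcal Y=\lambda_0^{-\varepsilon}e^{\beta(s-s_0)}Y$. Since $\beta<2\varepsilon$, (4.6) gives, while $\|f\|_t\le\eta$,
$$\partial_s\mathcal Y=(\mathcal L+\beta)\mathcal Y+O_{\mathcal H}(\lambda_0^\varepsilon). \tag{4.7}$$

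Take $\theta$ small, and then $T_0$ so small that $\lambda_0^\varepsilon\le\theta^2$. Fix $g$ with $\|g\|_{t=0}\le\theta$. Its contribution $\zeta_g$ to $\Pi\mathcal Y(s_0)$ is $O(\theta)$. For $|\zeta|\le\theta$ take
$$f(0)=g+h_{\zeta-\zeta_g}.$$
Then $\Pi\mathcal Y(s_0)=\zeta$ and $\|f\|_{t=0}+\|\mathcal Y(s_0)\|_{\mathcal H}\lesssim\theta$.

As long as $\|f\|_t\le\eta$ and $|\Pi\mathcal Y|\le\theta$, Duhamel's formula on $\ker\Pi$ gives $\|\mathcal Y\|_{\mathcal H}\lesssim\theta$. Then (4.4) becomes
$$\frac{d\mathcal E}{ds}\le C\theta^2\big(e^{-\varepsilon(s-s_0)}+e^{-2(\beta-\varepsilon)(s-s_0)}\big).$$
Integrating, $\|f\|_t\le C\theta\le\eta/2$ for small $\theta$. By the continuation criterion, the solution exists and obeys this bound up to the first time $s^*(\zeta)\in[s_0,\infty]$ at which $|\Pi\mathcal Y|=\theta$.

If $s^*(\zeta)$ is finite, (4.7) gives at that time
$$\frac12\frac d{ds}|\Pi\mathcal Y|^2\ge c_2\theta^2-C\theta^3>0.$$
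So $s^*$ is continuous wherever it is finite. Also $s^*=s_0$ on the sphere $|\zeta|=\theta$.

If $s^*$ were always finite, $\zeta\mapsto\Pi\mathcal Y(s^*(\zeta))$ would be a continuous retraction of the closed ball onto its boundary. This is impossible. Hence $s^*(\zeta)=\infty$ for some $\zeta$; if $\mathcal H_u=\{0\}$, this is immediate.

The corresponding solution exists on $[0,T)$ with $\|f\|_t\le C\theta$. The pointwise bounds follow from (4.1) and Lemma 10. Theorem 3 is proved. ∎

## 5. Proof of Theorem 1

At $r=r_*$ we have
$$\delta=\frac{(\sqrt\ell-1)^2}{(\sqrt\ell+1)^2}\quad(\ell\ge3),\qquad \delta=\frac{(2-\sqrt3)(\ell-\sqrt3)}{\ell+\sqrt3}\quad(\ell\le3).$$
This is positive exactly when $\ell>\sqrt3$, that is, when $\gamma<1+2/\sqrt3$. In that range, all but finitely many of the profiles of Theorem 2 have $\delta>0$.

Apply Theorem 3 to any of these profiles, with a constant background and any small $g\in C_c^\infty$. No symmetry is imposed on $g$. We obtain $\rho=c^\ell\approx d^{-\ell a}$ and
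$$\big|\lambda^az(x_i+\lambda y,t)-Z(y)\big|\lesssim\lambda^\varepsilon\langle y\rangle^{\varepsilon-a}\qquad\text{for }|y|\le\varrho/\lambda.$$
This proves Theorem 1. ∎

For the Euler equations the same argument applies to every $\gamma>1$.

## References

1. F. Merle, P. Raphaël, I. Rodnianski, J. Szeftel, *On the implosion of a compressible fluid I: Smooth self-similar inviscid profiles*, Ann. of Math. 196 (2022), 567–778.
2. F. Merle, P. Raphaël, I. Rodnianski, J. Szeftel, *On the implosion of a compressible fluid II: Singularity formation*, Ann. of Math. 196 (2022), 779–889.
3. T. Buckmaster, G. Cao-Labora, J. Gómez-Serrano, *Smooth imploding solutions for 3D compressible fluids*, arXiv:2208.09445.
4. G. Cao-Labora, J. Gómez-Serrano, J. Shi, G. Staffilani, *Non-radial implosion for compressible Euler and Navier–Stokes in $\mathbb T^3$ and $\mathbb R^3$*, arXiv:2310.05325.
5. F. Shao, S. Wang, D. Wei, Z. Zhang, *Blow-up of the 3-D compressible Navier–Stokes equations for monatomic gases*, arXiv:2501.15701.
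6. Y. Gu, X. Huang, *Implosion for the three-dimensional full compressible Navier–Stokes equations*, arXiv:2612.07259.
7. K. U. Kristiansen, P. Szmolyan, *Analytic weak-stable manifolds in unfoldings of saddle-nodes*, arXiv:2403.01488.
8. C. Rousseau, L. Teyssier, *Analytical moduli for unfoldings of saddle-node vector fields*, Mosc. Math. J. 8 (2008).
9. J. Chen, G. Cialdea, S. Shkoller, V. Vicol, *Vorticity blowup in 2D compressible Euler equations*, arXiv:2407.06455.
10. S. Kawashima, *Systems of a hyperbolic-parabolic composite type, with applications to the equations of magnetohydrodynamics*, doctoral thesis, Kyoto University, 1984.
11. A. Majda, *Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables*, Springer, 1984.
12. K.-J. Engel, R. Nagel, *One-Parameter Semigroups for Linear Evolution Equations*, Springer, 2000.
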